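# Harmonic approximations and the distortion of nilpotent groups in Alexandrov spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a finitely generated group of polynomial growth which is not virtually abelian. We show that every embedding of the ball of radius $R$ in $\Gamma$ into a CAT(0) space, or into an Alexandrov space of non-negative curvature, has distortion at least a constant multiple of $\sqrt{\log R}$. This bound is optimal, and we also determine exactly which compression rates are possible. Both results follow from a square function estimate for displacements along the commutator subgroup, which appears to be new already for the Heisenberg group. The proof uses telescoping energies, as does Hyde's proof of Dorronsoro's Theorem in metric measure spaces.

## 1. Introduction

By Pansu's Theorem [Pan], a Lipschitz function on the Heisenberg group is differentiable almost everywhere, and its derivative vanishes on the centre. Semmes [Se] deduced that the group has no bi-Lipschitz embedding into Euclidean space. The argument shows that the centre must collapse, but gives no rate. The optimal rate for Hilbert space targets was found by Austin, Naor and Tessera [ANT]. We state it in the form given in [LN].

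**Theorem 1.1.** *Let $\mathbb H$ be the discrete Heisenberg group, with generators $x,y$ and $z=[x,y]$. Every finitely supported $f\colon\mathbb H\to\ell^2$ satisfies*
$$
\sum_{t=1}^\infty\sum_{g\in\mathbb H}\frac{\|f(gz^t)-f(g)\|^2}{t^2}\lesssim\sum_{g\in\mathbb H}\big(\|f(gx)-f(g)\|^2+\|f(gy)-f(g)\|^2\big). \tag{1.1}
$$
*The least distortion of an embedding of the ball of radius $R\ge2$ in $\mathbb H$ into $\ell^2$ is comparable to $\sqrt{\log R}$.*

Here the *distortion* of an injective map is the product of its Lipschitz constant and that of its inverse. Estimates like (1.1) are called *vertical versus horizontal inequalities*. Lafforgue and Naor [LN] proved them for uniformly convex Banach spaces, and Ryoo [Ry] extended their work to groups of polynomial growth. Fässler and Orponen [FO] derived such inequalities from a version of Dorronsoro's Theorem. Quantitative collapse for $L^1$-valued maps has been applied to the sparsest cut problem [CKN, NY] and to the tree product conjecture [INS].

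In this paper we determine the rate of collapse when the target is curved. Pauls [Pau] proved that non-abelian simply connected nilpotent Lie groups do not embed quasi-isometrically into Alexandrov spaces of non-positive or non-negative curvature. Li [Li] made this quantitative, with distortion bounds of the form $(\log R)^c$ for some small $c>0$. As far as we know, the true order of growth has remained open for both signs of curvature and for every such group.

The linear results do not apply, since both classes of targets are very large. There are CAT(0) spaces containing expanders [Ko]. The Wasserstein space $\mathcal P_2(\mathbb R^3)$ has non-negative curvature and contains the square root of every finite metric space almost isometrically [ANN]. The proofs of (1.1) in [ANT, LN] are also unavailable, as they use unitary representations and Littlewood–Paley theory.

### Main results

Let $\mathcal Y$ be the class of metric spaces which are either CAT(0) or satisfy
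$$
\sum_{i,j}t_it_j\,d(p_i,p_j)^2\le2\sum_i t_i\,d(p_i,p)^2 \tag{1.2}
$$
for all points $p,p_1,\dots,p_m$ and all $t_i\ge0$ with $\sum t_i=1$. Every Alexandrov space of non-negative curvature satisfies (1.2), see [LS, St1]. We assume neither local compactness nor finite dimension.

**Theorem A.** *Let $\Gamma$ be a finitely generated group of polynomial growth which is not virtually abelian, let $d_\Gamma$ be a word metric on $\Gamma$, and let $Y\in\mathcal Y$.*

1. *Every embedding into $Y$ of the ball of radius $R\ge 2$ in $\Gamma$ has distortion at least $c\sqrt{\log R}$, where $c>0$ depends only on $(\Gamma,d_\Gamma)$.*
2. *Let $\rho\colon(0,\infty)\to[0,\infty)$ be non-decreasing. If $f\colon\Gamma\to Y$ is Lipschitz and $d(f(g),f(h))\ge\rho(d_\Gamma(g,h))$ for all $g\ne h$, then*
$$
\int_1^\infty\Big(\frac{\rho(t)}t\Big)^2\frac{dt}t<\infty. \tag{1.3}
$$

*Both statements are optimal. When $Y$ is an infinite-dimensional Hilbert space, distortion $O(\sqrt{\log R})$ is attained, as is every $\rho$ satisfying (1.3).*

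Thus, up to constants, curved targets of either sign do no better than Hilbert space. The optimality assertion is known [As, Te]. The lower bounds come from the following inequality.

**Theorem B.** *Let $G$ be a torsion-free nilpotent group with finite symmetric generating set $S$ and word length $|\cdot|$. Let $Y\in\mathcal Y$ and let $f\colon G\to Y$ be constant outside a finite set. Then*
$$
\sum_{k=0}^\infty4^{-k}\max_{\substack{v\in[G,G]\\|v|\le2^k}}\ \sum_{g\in G}d(f(g),f(gv))^2\lesssim\sum_{x\in S}\sum_{g\in G}d(f(g),f(gx))^2,
$$
*with an implicit constant depending only on $(G,S)$.*

Since $|z^t|\lesssim\sqrt t$ in $\mathbb H$, this extends (1.1) to every target in $\mathcal Y$. We obtain Theorem B from a statement about isometric actions.

**Theorem C.** *Let $G$ and $S$ be as in Theorem B, and let $G$ act by isometries on $Y\in\mathcal Y$. Then, for every $o\in Y$,*
$$
\sum_{k=0}^\infty4^{-k}\max_{\substack{v\in[G,G]\\|v|\le2^k}}d(o,vo)^2\lesssim\max_{x\in S}d(o,xo)^2,
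$$
*with an implicit constant depending only on $(G,S)$.*

### Additional remarks and further questions

Our strategy resembles Hyde's proof of Dorronsoro's Theorem in RCD spaces [Hy], which builds on [Ch]. That proof has two steps. First, the function is replaced at each dyadic scale by an energy minimiser. The minimal energies are monotone in the scale, so their increments telescope. Second, a higher order quantity, the Hessian, is controlled by these increments through a comparison of scales and an absorption argument.

This scheme needs neither the Fourier transform nor a semigroup, and so it can be used with non-linear targets. In our setting the displacement of a commutator takes the place of the Hessian. Our minimisation problems are simpler than those in [Hy]. For CAT(0) targets we use harmonic replacement along horizontal lines, where the telescoping is classical [Jo, BJLPS, Li]. In non-negative curvature we minimise over group elements with a prescribed image in the abelianisation.

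The main work is in the second step. Pauls played the convexity of a CAT(0) metric against the sublinear divergence of parallel horizontal lines. Lemma 5.1 is a quantitative form of his idea, and it handles commutators of length at least three. Commutators of length two are critical: the relevant convex function is a *squared* displacement, and the growth to be excluded is linear. Lemma 5.3 overcomes this by applying convexity along a geodesic whose far endpoint has been averaged in the vertical direction.

We do not know whether Theorem C holds in all 2-uniformly convex metric spaces, since our argument uses the exact constants in the CAT(0) inequalities.

### Outline

Section 2 collects facts about nilpotent groups and curvature. Section 3 introduces the coefficients $V_j$, which measure vertical displacement, and Section 4 proves the telescoping estimates. Theorem C is proved for CAT(0) spaces in Section 5 and under (1.2) in Section 6. Theorems B and A are deduced in Section 7.

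## 2. Preliminaries

Fix $G$ and $S$ as in Theorem B, and let $B(r)=\{g\in G:|g|\le r\}$. The letter $C$, and the constants implicit in $\lesssim$ and $\sim$, depend only on $(G,S)$ unless a subscript indicates otherwise. A number is *dyadic* if it belongs to $\{1,2,4,\dots\}$.

### Nilpotent groups

We write $[g,h]=g^{-1}h^{-1}gh$. Set $S_1=S$ and $S_{j+1}=\{[u,x]:u\in S_j,\ x\in S\}$.

By Malcev's theorem, $G$ is a cocompact lattice in a simply connected nilpotent Lie group. Let $\mathfrak g=\mathfrak g_1\supset\dots\supset\mathfrak g_{s+1}=0$ be the lower central series of its Lie algebra, and let $G_j=G\cap\exp\mathfrak g_j$. These subgroups are normal, and $[G,G]\subseteq G_2$. Fix a norm on $\mathfrak g$ and complements $\mathfrak g_j=\mathfrak m_j\oplus\mathfrak g_{j+1}$. We write $X_j$ for the $\mathfrak m_j$-component of $X\in\mathfrak g$, and identify $\mathfrak m_j$ with $\mathfrak g_j/\mathfrak g_{j+1}$.

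The first assertion below is part of Malcev's theory [Ra, Chapter II]. The others are due to Guivarc'h [Gu], see also [Br, Section 2].

**Theorem 2.1.** *The map $\pi_j\colon G_j\to\mathfrak m_j$ given by $\pi_j(g)=(\log g)_j$ is a homomorphism with kernel $G_{j+1}$, and its image is a lattice. Moreover, $\#B(2r)\lesssim\#B(r)$ and*
$$
|g|\sim\max_j\|(\log g)_j\|^{1/j},\qquad g\in G.
$$

We abbreviate $\pi=\pi_1$. The following routine consequences are proved in the appendix.

**Lemma 2.2.** *There is $C_0\ge1$ such that the following hold for all integers $M\ge1$ and all $r\ge1$.*

1. *For $g\in G$ and $v\in G_j$,*
$$
\|\pi g\|\le C_0|g|,\qquad|g^M|\le C_0\big(M\|\pi g\|+M^{1/2}|g|\big),\qquad|v^M|\le C_0M^{1/j}|v|.
$$
*Each $\xi\in\pi(G)$ equals $\pi g$ for some $g$ with $|g|\le C_0\|\xi\|$.*
2. *If $|v|\le r$ and $|h|\le Mr$, then $|h^{-1}vh|\lesssim M^{1-1/s}r$.*
3. *If $v\in G_j$ and $g\in G$, then $[v,g]\in G_{j+1}$, and $\pi_{j+1}[v,g]$ is a bilinear function of $(\pi_jv,\pi g)$. The set $\pi_j(S_j)$ spans $\mathfrak m_j$.*
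4. *Each $v\in G_j\cap B(r)$ can be written as $v=\big(\prod_{u\in S_j}u^{m_u}\big)v'v''$, where $|m_u|\lesssim r^j$, $|v'|\lesssim1$ and $v''\in G_{j+1}\cap B(Cr)$.*

### Displacement functions

For an isometry $g$ of a metric space, let $d_g(p)=d(p,gp)$. This function is 2-Lipschitz, and
$$
d_{g^{-1}}=d_g,\qquad d_{gh}\le d_g+d_h,\qquad d_g(hp)=d_{h^{-1}gh}(p). \tag{2.1}
$$

### Non-positive curvature

Our references are [BH, Chapters II.1–II.3] and [St2, Sections 2, 4 and 6]. In a CAT(0) space, write $(1-\theta)p\oplus\theta q$ for the point of the geodesic from $p$ to $q$ at distance $\theta d(p,q)$ from $p$. Among geodesic spaces, the CAT(0) spaces are characterised by
$$
d\big(w,(1-\theta)p\oplus\theta q\big)^2\le(1-\theta)d(w,p)^2+\theta d(w,q)^2-\theta(1-\theta)d(p,q)^2. \tag{2.2}
$$
The completion of a CAT(0) space is CAT(0). The metric is convex:
$$
d\big((1-\theta)p\oplus\theta q,\ (1-\theta)p'\oplus\theta q'\big)\le(1-\theta)d(p,p')+\theta d(q,q'). \tag{2.3}
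$$
Hence $d_g$ and $d_g^2$ are convex for every isometry $g$. Reshetnyak's quadruple inequality states that
$$
\big|d(p,q)^2+d(p',q')^2-d(p,q')^2-d(p',q)^2\big|\le2\,d(p,p')\,d(q,q'). \tag{2.4}
$$
Taking $p'=h^{-1}p$, $q=gp$ and $q'=gh'p$, for isometries $g,h,h'$, gives
$$
\big|d_g(p)^2+d_{hgh'}(p)^2-d_{gh'}(p)^2-d_{hg}(p)^2\big|\le2\,d_h(p)\,d_{h'}(p). \tag{2.5}
$$

If the space is complete, $\sum_{i=1}^Ld(\cdot,p_i)^2$ has a unique minimiser $\operatorname{bar}(p_1,\dots,p_L)$. It lies in the closed convex hull of the $p_i$, does not depend on their order, and is equivariant under isometries. It also satisfies
$$
d\big(\operatorname{bar}(p_1,\dots,p_L),\operatorname{bar}(q_1,\dots,q_L)\big)\le\frac1L\sum_{i=1}^Ld(p_i,q_i). \tag{2.6}
$$

### Non-negative curvature

Suppose that $Y$ satisfies (1.2) and that $g,h$ are isometries of $Y$. Applying (1.2) with equal weights to the four points $g^{\pm1}p$, $h^{\pm1}p$ gives, at every $p\in Y$,
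$$
d_{g^2}^2+d_{h^2}^2+d_{gh}^2+d_{hg}^2+d_{g^{-1}h}^2+d_{gh^{-1}}^2\le8d_g^2+8d_h^2. \tag{2.7}
$$

To cut off maps into $Y$ we use a cone which also appears in [LMS]. Let $\widehat Y$ be $Y\times[0,\infty)$ with $Y\times\{0\}$ collapsed to a point, and set
$$
\hat d\big((p,\lambda),(q,\mu)\big)^2=(\lambda-\mu)^2+2\lambda\mu\big(1-e^{-d(p,q)^2}\big). \tag{2.8}
$$

**Lemma 2.3.** *If $Y$ satisfies (1.2), then $\hat d$ is a metric which satisfies (1.2).*

*Proof.* Consider points $(p,\mu)$ and $(p_i,\lambda_i)$, with weights $t_i$. Put $\omega_i=t_i\lambda_ie^{-d(p_i,p)^2}$ and $W=\sum\omega_i$. The right-hand side of (1.2) for $\hat d$, minus the left-hand side, is twice
$$
\mu^2-2\mu W+\sum_{i,j}\omega_i\omega_j\exp\big(d(p_i,p)^2+d(p_j,p)^2-d(p_i,p_j)^2\big).
$$
By $e^t\ge1+t$ and (1.2) in $Y$, the last sum is at least $W^2$. So the expression is at least $(\mu-W)^2\ge0$.

In particular, $\hat d(P_1,P_2)^2\le\hat d(P_1,P)^2/(1-t)+\hat d(P_2,P)^2/t$ for all $P,P_1,P_2\in\widehat Y$ and $t\in(0,1)$. Taking the infimum over $t$ gives the triangle inequality. The other axioms are clear from (2.8). ∎

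## 3. Properties of the $V$-coefficients

Until the end of Section 6, we fix an isometric action of $G$ on $Y\in\mathcal Y$ and a point $o\in Y$. Theorem C is trivial if $o$ is a fixed point. Otherwise we rescale the metric so that $\max_{x\in S}d_x(o)=1$. Then $d_g(o)\le|g|$ for all $g$.

For $j\ge2$, $r>0$ and dyadic $n$, define
$$
V_j(r)=\max_{v\in G_j\cap B(r)}d_v(o),\qquad U_j(n)=\max_{u\in S_j}d_{u^{n^j}}(o),
$$
and set $V=V_2$. The function $V_j$ is non-decreasing, satisfies $V_j(r)\le r$, and vanishes if $r<1$ or $j>s$. By Lemma 2.2(1), $U_j(n)\lesssim n$.

Fix an integer $N\ge0$, on which no constant will depend, and write
$$
\|\phi\|_N^2=\sum_{k=0}^N4^{-k}\phi(2^k)^2.
$$
Since $[G,G]\subseteq G_2$, Theorem C follows from the next statement on letting $N\to\infty$.

**Proposition 3.1.** *We have $\|V\|_N\lesssim1$.*

We prepare for its proof with two lemmas. The first describes the effect of changing scale.

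**Lemma 3.2.** *For $\lambda>0$, we have $\|V_j(\lambda\,\cdot)\|_N^2\le4\lambda^2\big(\|V_j\|_N^2+\log_2^+(2\lambda)\big)$.*

*Proof.* Choose $m\in\mathbb Z$ with $2^{m-1}<\lambda\le2^m$. The left-hand side is at most $4^m\sum_{i=m}^{N+m}4^{-i}V_j(2^i)^2$. The terms of this sum with $i<0$ vanish, and those with $i>N$ are at most 1. ∎

The second reduces the estimates to dyadic powers of finitely many commutators.

**Lemma 3.3.** *For $2\le j\le s$, we have $\|V_j\|_N\lesssim\|U_j\|_N+\|V_{j+1}\|_N+1$.*

*Proof.* Apply Lemma 2.2(4) with $r=2^k$, and expand each $|m_u|$ in base $2^j$. By (2.1),
$$
2^{-k}V_j(2^k)\lesssim\sum_{0\le i\le k+C}2^{i-k}\cdot2^{-i}U_j(2^i)+2^{-k}+2^{-k}V_{j+1}(C2^k).
$$
Take the $\ell^2$ norm over $0\le k\le N$. For the first term use Young's convolution inequality, and note that the indices $N<i\le N+C$ contribute $O(1)$. For the last term use Lemma 3.2. ∎

## 4. Estimating the energy gaps

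This section parallels the first step of the scheme in [Hy]. We minimise an energy at each dyadic scale and sum the differences between consecutive scales.

### Harmonic replacement along lines

Suppose that $Y$ is CAT(0), and let $x\in S$. For $k\ge0$, let $f_k\colon\mathbb R\to Y$ agree with $i\mapsto x^io$ on $2^k\mathbb Z$ and be harmonic, that is, a constant speed geodesic, on each complementary interval. Its energy per unit length is
$$
E_k(x)=4^{-k}d_{x^{2^k}}(o)^2.
$$
By (2.1), $1\ge E_0(x)\ge E_1(x)\ge\dots\ge0$. Define the non-decreasing function
$$
H(r)=\sum_{x\in S}\ \sum_{k\ge0,\ 2^k\le r}2^k\big(E_k(x)-E_{k+1}(x)\big)^{1/2}.
$$

**Lemma 4.1.** *Let $x\in S$, let $n$ and $\lambda$ be dyadic, and let $i\in\{0,\dots,n\}$. Then*
$$
d\big(x^io,\ (1-\tfrac in)o\oplus\tfrac in\,x^no\big)\le H(n), \tag{4.1}
$$
$$
4d_{x^n}(o)^2-d_{x^{2n}}(o)^2\le4H(n)^2, \tag{4.2}
$$
$$
\|H(\lambda\,\cdot)\|_N\lesssim\lambda. \tag{4.3}
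$$

*Proof.* The maps $f_k$ and $f_{k+1}$ agree at even multiples of $2^k$. At an odd multiple $t$, inequality (2.2) with $\theta=\frac12$ and $w=f_k(t)$ gives
$$
d(f_k(t),f_{k+1}(t))^2\le d_{x^{2^k}}(o)^2-\tfrac14d_{x^{2^{k+1}}}(o)^2=4^k\big(E_k(x)-E_{k+1}(x)\big).
$$
By (2.3), the same bound holds for all $t\in\mathbb R$. Taking square roots and summing over $2^k<n$ proves (4.1). Inequality (4.2) holds by the definition of $H$.

Finally, Young's inequality and telescoping give
$$
\sum_{k=0}^\infty4^{-k}H(2^k)^2\lesssim\sum_{x\in S}\sum_{k=0}^\infty\big(E_k(x)-E_{k+1}(x)\big)\le\#S.
$$
Shifting the index proves (4.3). ∎

### Minimisers with prescribed horizontal part

The next construction makes sense for any $Y$. Let $A=2C_0$ and, for $\xi\in\pi(G)$, set
$$
\Lambda(\xi)=\min\big\{d_g(o)^2:\ \pi g=\xi,\ |g|\le A\|\xi\|\big\}.
$$
The set of competitors is finite, and it is non-empty by Lemma 2.2(1). We call an element attaining the minimum a *minimiser for $\xi$*. Clearly $\Lambda(\xi)\le A^2\|\xi\|^2$, and in particular $\Lambda(0)=0$. Inverting and squaring a minimiser shows that $\Lambda(-\xi)=\Lambda(\xi)$ and $\Lambda(2\xi)\le4\Lambda(\xi)$.

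For $K\ge1$ and dyadic $n$, define
$$
D_K(n)^2=\sum_{\xi\in\pi(G),\ \|\xi\|\le K}\big(4\Lambda(n\xi)-\Lambda(2n\xi)\big).
$$
This is a finite sum of non-negative terms.

**Lemma 4.2.** *We have $\|D_K\|_N\lesssim_K1$.*

*Proof.* For each $\xi$, the sum $\sum_{k=0}^N4^{-k}\big(4\Lambda(2^k\xi)-\Lambda(2^{k+1}\xi)\big)$ telescopes and is at most $4\Lambda(\xi)$. ∎

## 5. Estimating the $V$-coefficients in CAT(0) spaces

We now prove Proposition 3.1 when $Y$ is CAT(0). The action extends to the completion, so we may assume that $Y$ is complete. We first show that the deeper layers are small compared with $V$.

**Lemma 5.1.** *For each $j\ge3$ and $\varepsilon>0$, we have $\|V_j\|_N\le\varepsilon\|V\|_N+C_\varepsilon$.*

*Proof.* We use downward induction on $j$. There is nothing to prove for $j>s$, so let $3\le j\le s$. Let $T$ and $M$ be dyadic, to be chosen below.

Take $u=[u',x]\in S_j$, with $u'\in S_{j-1}$ and $x\in S$. For dyadic $n\ge T$, put
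$$
v=(u')^{(n/T)^{j-1}},\qquad t=T^{j-1}n.
$$
Then $v\in G_2$, because $j\ge3$, and $|v|\le Cn/T$. By Lemma 2.2(3), the elements $u^{n^j}$ and $[v,x^t]$ agree modulo $G_{j+1}$. Both have length $O(t)$, so (2.1) gives
$$
d_{u^{n^j}}(o)\le d_v(o)+d_v(x^to)+V_{j+1}(Ct).
$$

By (4.1), the point $x^to$ is within $H(Mt)$ of $(1-\frac1M)o\oplus\frac1M\,x^{Mt}o$. As $d_v$ is convex and 2-Lipschitz,
$$
d_v(x^to)\le d_v(o)+M^{-1}d_{x^{-Mt}vx^{Mt}}(o)+2H(Mt).
$$
The element $x^{-Mt}vx^{Mt}$ lies in $G_2$, and has length at most $CM^{1-1/s}t$ by Lemma 2.2(2). Hence, for $n\ge T$,
$$
U_j(n)\le2V(Cn/T)+M^{-1}V\big(CM^{1-1/s}T^sn\big)+2H(MT^sn)+V_{j+1}(CT^sn).
$$
For $n<T$ we use $U_j(n)\lesssim n$. Lemmas 3.2 and 3.3 and (4.3) now give
$$
\|V_j\|_N\le C\big(T^{-1}+M^{-1/s}T^s\big)\|V\|_N+CT^s\|V_{j+1}\|_N+C_{T,M}.
$$
Choose $T$, and then $M$, so that the first coefficient is at most $\varepsilon/2$. Then apply the induction hypothesis with $\varepsilon/(2CT^s)$ in place of $\varepsilon$. ∎

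Next we want to compute modulo $G_3$. The triangle inequality would give errors in squared displacements which are linear in $V_3$, whereas we need them to be quadratic.

Let $\mathcal K(R)$ be the closed convex hull of $B(R)o$. Since $d_g$ is convex and continuous,
$$
d_g(p)\le\max_{h\in B(R)}d_{h^{-1}gh}(o)\qquad\text{for }p\in\mathcal K(R). \tag{5.1}
$$
Put $C_1=2C_0+4$ and
$$
Z(R)^2=\sum_{i=0}^\infty2^{-i}\,V_3\big(C_12^{i/3}R\big)^2.
$$
Then $V_3(R)\le Z(R)$. Since $\sum_i2^{-i/3}(1+i)<\infty$, Lemma 3.2 gives
$$
\|Z(\lambda\,\cdot)\|_N\lesssim_\lambda\|V_3\|_N+1. \tag{5.2}
$$

**Lemma 5.2.** *If $p\in\mathcal K(R)$, and $g,g'\in B(R)$ agree modulo $G_3$, then $|d_g(p)^2-d_{g'}(p)^2|\le Z(R)^2$.*

*Proof.* Let $v_i=(g^{-1}g')^{2^i}\in G_3$, so that $|v_i|\le2C_02^{i/3}R$. Set
$$
\Delta_i=d_{gv_i}(p)^2-d_g(p)^2.
$$
Apply (2.5) with $h=gv_ig^{-1}$ and $h'=v_i$. Since $hg=gh'=gv_i$ and $hgh'=gv_{i+1}$, this and (5.1) yield
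$$
|\Delta_{i+1}-2\Delta_i|\le2\,d_{gv_ig^{-1}}(p)\,d_{v_i}(p)\le2V_3\big(C_12^{i/3}R\big)^2.
$$
By (5.1) again, $|\Delta_i|\lesssim2^{2i/3}R^2$, so $2^{-i}\Delta_i\to0$. Therefore
$$
|\Delta_0|\le\sum_{i\ge0}\big|2^{-i-1}\Delta_{i+1}-2^{-i}\Delta_i\big|\le Z(R)^2.\qquad∎
$$

We come to the main estimate. Its first term involves the scale $T^{3/4}n$ with the coefficient $T^{-1}$, and this mismatch is what allows the term to be absorbed.

**Lemma 5.3.** *Let $x,y\in S$, let $n$ be dyadic and let $T\ge4$ be a power of 4. Then*
$$
d_{[y^n,x^n]}(o)\lesssim T^{-1}V\big(CT^{3/4}n\big)+H(Tn)+Z(CTn).
$$

*Proof.* Write
$$
a=x^n,\qquad b=y^n,\qquad c=[b,a],\qquad\ell=d_b(o),\qquad\eta=d_c(o).
$$
Let $\equiv$ denote equality modulo $G_3$. Since $a^{-1}ba=bc$ and $c$ is central modulo $G_3$, we have
$$
a^{-t}ba^t\equiv bc^t\equiv c^tb,\qquad t\in\mathbb Z. \tag{5.3}
$$

Let $L=T^{3/2}$. For $0\le i\le L$, Lemma 2.2(1) gives $|c^i|\le4C_0T^{3/4}n$. Put
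$$
\Theta=V\big(4C_0T^{3/4}n\big),\qquad\sigma=\Theta/T+H(Tn),\qquad w=\operatorname{bar}(o,co,\dots,c^{L-1}o).
$$
Closed balls are convex, so $d(o,w)\le\Theta$. As $cw=\operatorname{bar}(c^Lo,co,\dots,c^{L-1}o)$, inequality (2.6) gives $d_c(w)\le\Theta/L$. Thus
$$
d_{c^T}(w)^2\le T^2\Theta^2/L^2=\Theta^2/T. \tag{5.4}
$$
Define
$$
p_\pm=(1-\tfrac1T)o\oplus\tfrac1T\,a^{\pm T}w,\qquad q_\pm=a^{\mp1}p_\pm.
$$
By (2.3), replacing $w$ with $o$ moves $p_\pm$ by at most $\Theta/T$. So (4.1), applied to the generators $x^{\pm1}$, gives
$$
d(q_\pm,o)=d(p_\pm,a^{\pm1}o)\le\sigma. \tag{5.5}
$$

Choose $R=CTn$ with $C$ large enough that $o,w,q_\pm\in\mathcal K(R)$ and that all group elements compared below lie in $B(R)$. Write $Z=Z(R)$. We estimate
$$
\Sigma=d_b(p_+)^2+d_b(p_-)^2
$$
from above and from below.

*The upper bound.* The point $w$ lies in the closed convex hull of the points $c^io$, $0\le i<L$, and $c^{-i}bc^i\equiv b$. Convexity and Lemma 5.2 therefore give $d_b(w)^2\le\ell^2+Z^2$. By (2.5), Lemma 5.2 and (5.4),
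$$
\begin{aligned}
d_{bc^T}(w)^2+d_{c^{-T}b}(w)^2&\le d_b(w)^2+d_{c^{-T}bc^T}(w)^2+2d_{c^T}(w)^2\\
&\le2\ell^2+2\Theta^2/T+3Z^2.
\end{aligned}
$$
Using (2.1), (5.3) and Lemma 5.2, we deduce that
$$
d_b(a^Tw)^2+d_b(a^{-T}w)^2\le2\ell^2+2\Theta^2/T+5Z^2.
$$
Convexity of $d_b^2$ along the geodesics from $o$ to $a^{\pm T}w$ now gives
$$
\Sigma\le2\big(1-\tfrac1T\big)\ell^2+\tfrac1T\big(2\ell^2+2\Theta^2/T+5Z^2\big)\le2\ell^2+2\sigma^2+5Z^2. \tag{5.6}
$$

*The lower bound.* Fix a sign, and write $q=q_\pm$ and $g=bc^{\pm1}$. By (2.1), (5.3) and Lemma 5.2,
$$
d_b(p_\pm)^2\ge d_g(q)^2-Z^2.
$$
By (5.5), $d(q,o)\le\sigma$ and $d(gq,bo)=d(c^{\pm1}q,o)\le\sigma+\eta$. Apply (2.4) to the pairs $(q,o)$ and $(gq,bo)$, and then use the triangle inequality:
$$
\begin{aligned}
d_g(q)^2+\ell^2+2\sigma(\sigma+\eta)&\ge d(q,bo)^2+d(g^{-1}o,q)^2\\
&\ge\tfrac12d(g^{-1}o,bo)^2=\tfrac12d_{bc^{\pm1}b}(o)^2.
\end{aligned}
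$$
Now $bcb\equiv b^2c$ and $bc^{-1}b\equiv c^{-1}b^2$. Summing over the two signs and using Lemma 5.2, we get
$$
\Sigma+2\ell^2+4\sigma(\sigma+\eta)+3Z^2\ge\tfrac12d(co,b^{-2}o)^2+\tfrac12d(co,b^2o)^2.
$$
Let $m$ be the midpoint of $b^{-2}o$ and $b^2o$. By (2.2),
$$
\Sigma+2\ell^2+4\sigma(\sigma+\eta)+3Z^2\ge d(co,m)^2+\tfrac14d_{b^4}(o)^2. \tag{5.7}
$$

*Conclusion.* Combining (5.6) and (5.7) gives
$$
d(co,m)^2\le\Big(4\ell^2-\tfrac14d_{b^4}(o)^2\Big)+6\sigma^2+4\sigma\eta+8Z^2.
$$
By (4.2), the bracket is at most $4H(n)^2+H(2n)^2\le5\sigma^2$. By (4.1), translated by $b^{-2}$, we have $d(o,m)\le H(4n)\le\sigma$. Hence
$$
\eta^2\le2d(co,m)^2+2\sigma^2\le24\sigma^2+8\sigma\eta+16Z^2.
$$
Since $8\sigma\eta\le\eta^2/2+32\sigma^2$, we conclude that $\eta\lesssim\sigma+Z$. ∎

*Proof of Proposition 3.1 for CAT(0) spaces.* We may assume $s\ge2$. The elements $[y,x]^{n^2}$ and $[y^n,x^n]$ agree modulo $G_3$ and have length $O(n)$. As $V_3\le Z$, the bound in Lemma 5.3 also holds for $U_2(n)$. By Lemmas 3.2 and 3.3, together with (4.3) and (5.2),
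$$
\|V\|_N\le CT^{-1/4}\|V\|_N+C_T\big(\|V_3\|_N+1\big).
$$
Fix $T$ so that $CT^{-1/4}\le\frac14$, and apply Lemma 5.1 with $\varepsilon=1/(4C_T)$. This gives $\|V\|_N\le\frac12\|V\|_N+C$. Since $\|V\|_N$ is finite, the proposition follows. ∎

## 6. Estimating the $V$-coefficients in non-negative curvature

We now prove Proposition 3.1 when $Y$ satisfies (1.2). Define the *excess* of $g\in G$ by
$$
\operatorname{ex}(g)=d_g(o)^2-\Lambda(\pi g).
$$
Minimisers and their inverses have excess zero, while $\operatorname{ex}(v)=d_v(o)^2$ for $v\in G_2$. Our aim is therefore to show that products of minimisers have small excess.

For $K\ge1$ and dyadic $n$, let
$$
\mathcal A(K,n)=\{g\in B(Kn):\pi g\in n\,\pi(G)\}.
$$
This set is symmetric, and a product of two of its elements lies in $\mathcal A(2K,n)$.

**Lemma 6.1.** *For each $K$ there is $K'$, depending only on $K$ and $(G,S)$, such that $\operatorname{ex}(g)\ge-D_{K'}(n)^2$ for all dyadic $n$ and all $g\in\mathcal A(K,n)$.*

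*Proof.* Let $\xi=\pi g$. If $\xi=0$, the claim is clear. Otherwise $\|\xi\|\gtrsim n$, because $\pi(G)$ is discrete. So there is an integer $m\geq 1$, depending only on $K$ and $(G,S)$, with $|g|\le2^{m/2}\|\xi\|$.

By Lemma 2.2(1), $|g^{2^m}|\le A\|2^m\xi\|$. Thus $g^{2^m}$ is a competitor for $\Lambda(2^m\xi)$, and
$$
d_g(o)^2\ge4^{-m}\Lambda(2^m\xi)=\Lambda(\xi)-\sum_{i=0}^{m-1}4^{-i-1}\big(4\Lambda(2^i\xi)-\Lambda(2^{i+1}\xi)\big).
$$
The last sum is at most $D_{K'}(n)^2$ for $K'=2^mC_0K$. ∎

The next lemma uses the classical observation that a one-sided parallelogram inequality reverses when it is applied to the diagonals.

**Lemma 6.2.** *For each $K$ there is $K''$, depending only on $K$ and $(G,S)$, such that for all dyadic $n$ and all $g,h\in\mathcal A(K,n)$,*
$$
\operatorname{ex}(gh)\le8\operatorname{ex}(g)+8\operatorname{ex}(h)+13D_{K''}(n)^2.
$$

*Proof.* Let $K_1=2AC_0K$. Choose $K''\ge C_0K_1$ so that Lemma 6.1 holds for $2K_1$ with the constant $K''$, and write $D=D_{K''}(n)$. For $\xi,\zeta\in\pi(G)$, set
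$$
P(\xi,\zeta)=\Lambda(\xi+\zeta)+\Lambda(\xi-\zeta)-2\Lambda(\xi)-2\Lambda(\zeta).
$$

First take any $g,h\in\mathcal A(K_1,n)$, with $\xi=\pi g$ and $\zeta=\pi h$. By Lemma 6.1 and the definition of $D$,
$$
d_{g^2}(o)^2\ge\Lambda(2\xi)-D^2\ge4\Lambda(\xi)-2D^2,
$$
and likewise for $h^2$. Lemma 6.1 also applies to $hg$, $g^{-1}h$ and $gh^{-1}$. Inserting these five lower bounds into (2.7) gives
$$
\operatorname{ex}(gh)+2P(\xi,\zeta)\le8\operatorname{ex}(g)+8\operatorname{ex}(h)+7D^2. \tag{6.1}
$$

Now let $g,h\in\mathcal A(K,n)$, and let $g',h'$ be minimisers for $\xi+\zeta$ and $\xi-\zeta$. These lie in $\mathcal A(K_1,n)$. Applying (6.1) to them, and using $\operatorname{ex}(g'h')\ge-D^2$, we find that $P(\xi+\zeta,\xi-\zeta)\le4D^2$. On the other hand,
$$
\begin{aligned}
P(\xi+\zeta,\xi-\zeta)&=\Lambda(2\xi)+\Lambda(2\zeta)-2\Lambda(\xi+\zeta)-2\Lambda(\xi-\zeta)\\
&\ge-2P(\xi,\zeta)-2D^2.
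\end{aligned}
$$
Hence $2P(\xi,\zeta)\ge-6D^2$. Substituting this into (6.1) proves the lemma. ∎

*Proof of Proposition 3.1 under (1.2).* Let $2\le j\le s$, and let $u\in S_j$ be the iterated commutator of $x_1,\dots,x_j\in S$. For dyadic $n$, let $g_i$ be a minimiser for $n\pi(x_i)$, and let $u_n$ be the corresponding iterated commutator of $g_1,\dots,g_j$.

The element $u_n$ is a word of bounded length in the $g_i^{\pm1}$, which lie in $\mathcal A(AC_0,n)$ and have excess zero. Applying Lemma 6.2 a bounded number of times, we find $K\lesssim1$ such that
$$
d_{u_n}(o)^2=\operatorname{ex}(u_n)\lesssim D_K(n)^2.
$$
By Lemma 2.2(3), $u_n$ and $u^{n^j}$ agree modulo $G_{j+1}$. Both have length $O(n)$, so
$$
U_j(n)\lesssim D_K(n)+V_{j+1}(Cn).
$$
Lemmas 3.2, 3.3 and 4.2 give $\|V_j\|_N\lesssim\|V_{j+1}\|_N+1$. Since $V_{s+1}=0$, downward induction yields $\|V\|_N\lesssim1$. ∎

This completes the proof of Theorem C.

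## 7. Estimating the distortion

*Proof of Theorem B.* Suppose that $f=y_0$ outside a finite set. Let $Y'$ be the set of all maps $G\to Y$ with this property, with the metric
$$
d(F,F')^2=\sum_{g\in G}d(F(g),F'(g))^2.
$$
Inequalities (1.2) and (2.2) can be summed over $g$, with geodesics taken pointwise in the second case. Hence $Y'\in\mathcal Y$. The formula $(hF)(g)=F(gh)$ defines an isometric action of $G$ on $Y'$. Apply Theorem C with $o=f$. ∎

Now let $\Gamma$ be as in Theorem A, and allow constants to depend on $(\Gamma,d_\Gamma)$. By Gromov's theorem [Gr], $\Gamma$ has a torsion-free nilpotent subgroup $G$ of finite index. This subgroup is finitely generated and non-abelian, and its word metric is comparable to $d_\Gamma$.

Since $\mathfrak m_2\ne0$, Lemma 2.2(3) provides $z\in S_2$ with $\pi_2z\ne0$. By Theorem 2.1, the elements $z_k=z^{4^k}\in[G,G]$ satisfy
$$
d_\Gamma(1,z_k)\sim|z_k|\sim2^k. \tag{7.1}
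$$
Both lower bounds in Theorem A follow from the next lemma, in which $B_\Gamma(R)$ is the ball of radius $R$ about the identity in $\Gamma$.

**Lemma 7.1.** *There is $c>0$ with the following property. Let $\rho\geq 0$ be non-decreasing, and let $f\colon B_\Gamma(R)\to Y\in\mathcal Y$ be 1-Lipschitz with $d(f(g),f(h))\ge\rho(d_\Gamma(g,h))$ for $g\ne h$. Then*
$$
\sum_{k\ge0,\ 2^k\le cR}4^{-k}\rho(c2^k)^2\lesssim1.
$$

*Proof.* The sum is empty if $R<1/c$, so we may assume that $R$ is large. Choose an integer $n\sim R$ with $B(3n)\subseteq B_\Gamma(R)$, and put $\phi(g)=\min\{1,(3-|g|/n)_+\}$ on $G$. We define a map $F$ on $G$, constant where $\phi=0$, as follows.

If $Y$ is CAT(0), let $F(g)=(1-\phi(g))f(1)\oplus\phi(g)f(g)$ on $B(3n)$, and let $F=f(1)$ elsewhere.

If $Y$ satisfies (1.2), apply Lemma 2.3 to $(Y,d/(2R))$ and multiply the cone metric by $2R$. Let $F(g)=(f(g),\phi(g))$ on $B(3n)$, and let $F$ be the apex elsewhere.

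In both cases $F$ takes values in a member of $\mathcal Y$. Since $\phi$ is $1/n$-Lipschitz, (2.3) or (2.8) shows that $F$ is $C$-Lipschitz. Moreover,
$$
d(F(g),F(h))\ge d(f(g),f(h))\qquad\text{for }g,h\in B(2n).
$$
In the second case this holds because $2(1-e^{-t})\ge t$ on $[0,1]$.

Apply Theorem B to $F$. The right-hand side is at most $C\,\#B(3n)\lesssim\#B(n)$. On the left-hand side, keep only $g\in B(n)$ and the elements $v=z_k$ with $|z_k|\le n$. The result follows from (7.1) and the monotonicity of $\rho$. ∎

*Proof of Theorem A.* Suppose that $B_\Gamma(R)$ embeds into $Y$ with distortion $\kappa$. After rescaling $Y$, Lemma 7.1 applies with $\rho(t)=t/\kappa$. It gives $\log R\lesssim\kappa^2$ for large $R$, and for bounded $R$ this follows from $\kappa\ge1$. This proves (1).

For (2), rescale $Y$ so that $f$ is 1-Lipschitz, and let $R\to\infty$ in Lemma 7.1. As $\rho$ is non-decreasing, convergence of the resulting series is equivalent to (1.3).

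For completeness, we recall the standard construction which shows optimality, compare [As, Te]. For $k\ge0$, define $\Phi_k\colon\Gamma\to\ell^2(\Gamma)$ by
$$
\Phi_k(g)=\big(\#B_\Gamma(2^k)\big)^{-1/2}\big(2^{k-1}-d_\Gamma(g,\cdot)\big)_+.
$$
Checking on edges shows that $\Phi_k$ is $\sqrt2$-Lipschitz. If $d_\Gamma(g,h)\ge2^k$, then $\Phi_k(g)$ and $\Phi_k(h)$ have disjoint supports, and volume doubling gives $\|\Phi_k(g)-\Phi_k(h)\|\gtrsim2^k$.

For a non-negative sequence $(\alpha_k)\in\ell^2$, the map $\Phi=\bigoplus_k\alpha_k(\Phi_k-\Phi_k(1))$ is therefore $\sqrt2\,\|\alpha\|_{\ell^2}$-Lipschitz, and
$$
\|\Phi(g)-\Phi(h)\|\gtrsim\alpha_k2^k\qquad\text{whenever }2^k\le d_\Gamma(g,h)<2^{k+1}.
$$
Taking $\alpha_k=1$ for $2^k\le2R$, and $\alpha_k=0$ otherwise, gives distortion $O(\sqrt{\log R})$ on $B_\Gamma(R)$. If $\rho$ satisfies (1.3), take $\alpha_k=C2^{-k}\rho(2^{k+1})$. ∎

## Appendix A. Proof of Lemma 2.2

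*Proof of (1).* The three inequalities follow from Theorem 2.1 and $\log(g^M)=M\log g$. For the third, note that $(\log v)_i=0$ for $i<j$. The last assertion holds because $\pi(S)$ generates the lattice $\pi(G)$, on which the word length is comparable to the norm. ∎

*Proof of (2).* We have $\log(h^{-1}vh)=e^{-\operatorname{ad}\log h}\log v$. Expanding $\log h$ and $\log v$ into components expresses this as a sum of boundedly many iterated brackets, each containing exactly one component of $\log v$.

A bracket whose indices add up to $i$ lies in $\mathfrak g_i$, and has norm $O(M^{i-1}r^i)$ by Theorem 2.1. Only brackets with $i\le j$ contribute to the $\mathfrak m_j$-component. As $M,r\ge1$, this component has norm $O(M^{j-1}r^j)$. Now apply Theorem 2.1 again. ∎

*Proof of (3).* By the Baker–Campbell–Hausdorff formula, $\log[v,g]$ equals the Lie bracket of $\log v$ and $\log g$ modulo $\mathfrak g_{j+2}$. The Lie bracket induces a bilinear map $\mathfrak m_j\times\mathfrak m_1\to\mathfrak m_{j+1}$ whose image spans $\mathfrak m_{j+1}$. This gives the first assertion. The second follows by induction, since $\pi(S)$ spans $\mathfrak m_1$. ∎

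*Proof of (4).* By (3), $\pi_j(S_j)$ contains a basis of $\mathfrak m_j$. This basis generates a subgroup of finite index in the lattice $\pi_j(G_j)$. Fix finitely many elements of $G_j$ whose images represent its cosets.

Since $\|\pi_jv\|\lesssim r^j$, we can write $\pi_jv=\sum_um_u\pi_ju+\pi_jv'$, where $v'$ is one of these elements and $|m_u|\lesssim r^j$. Define $v''$ by the required identity. Then $v''\in\ker\pi_j=G_{j+1}$, and $|v''|\lesssim r$ by (1). ∎
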